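\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm,enumerate}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\GL}{GL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{nonumbering}{Theorem}
\newtheorem*{convention}{Conventions}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title{On isospectral Riemann surfaces of genus 3}
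\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give two explicit smooth plane quartics whose hyperbolic metrics are isospectral but not isometric. This settles the existence problem for isospectral Riemann surfaces in genus 3; the smallest genus previously known was 4.
\end{abstract}

\maketitle

\section{Introduction}

A compact Riemann surface $X$ of genus $g\ge 2$ carries a unique conformal metric of curvature $-1$. Two such surfaces are called \emph{isospectral} if their Laplace operators have the same eigenvalues, with the same multiplicities. By a theorem of Huber, it is equivalent to ask that their closed geodesics have the same lengths, again with multiplicities \cite[Chapter 9]{Bu2}.

The spectrum comes close to determining the surface. Only finitely many surfaces can share a given spectrum \cite{McK}, and a generic surface is determined by its spectrum up to isometry \cite{Wo}. Nevertheless, Vign\'eras \cite{Vi} found isospectral surfaces that are not isometric, and Sunada \cite{Su} gave a general method for producing them from finite groups.

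This raised the problem of finding the genera in which such pairs exist. Buser \cite{Bu1} constructed them for $g=5$ and for all $g\ge 7$, and Brooks--Tse \cite{BT} for $g=4$ and $g=6$. To our knowledge the cases $g=2$ and $g=3$ have remained open since then (cf.\ \cite[Chapter 12]{Bu2}). In these two genera there are examples of \emph{variable} curvature, due to Brooks--Tse \cite{BT} for $g=3$ and to Barden--Kang \cite{BK} for $g=2$ and $g=3$.

In this note we settle the case $g=3$.

\begin{nonumbering}[=Theorems \ref{main} and \ref{main1}]
For $\sigma=\pm\sqrt{2+\sqrt5}$, let $C_\pm\subset\PP^2$ be the curve defined by
\begin{equation}\label{quartic}
F_\sigma:=x^4+y^4+\sigma z^4-\frac{\sigma+4}{2}\,(x^2+y^2)z^2+\frac{(\sigma-2)^2+4}{2(\sigma-2)}\,x^2y^2=0\ .
\end{equation}
Then $C_+$ and $C_-$ are smooth curves of genus 3. Equipped with their hyperbolic metrics, they are isospectral and not isometric.

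In particular, isospectral non-isometric compact Riemann surfaces exist in every genus $g\ge 3$.
\end{nonumbering}

Both curves are $(\ZZ/2\ZZ)^2$-covers of one and the same sphere with six cone points. The spectrum of each therefore splits into four pieces, one for every character. Two of the pieces are visibly the same for $C_+$ and $C_-$. To compare the others we descend one step further, to the double of the regular right-angled pentagon. There the remaining pieces are matched by two different rotations of the pentagon. That the curves are not isometric is checked with two classical invariants of plane quartics.

The general principle, that isomorphic induced representations give equal spectra, is Sunada's \cite{Su}. We also use that the two-dimensional representation of the dihedral group of order 8 is induced from either of its two Klein four-subgroups. This fact was applied to isospectrality by Band--Parzanchevski--Ben-Shach \cite{BPB}, and it underlies the mixed Dirichlet--Neumann examples of \cite{JLNP}.

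\begin{convention}
The hyperbolic plane is denoted by $\HH$. Isometries are allowed to reverse the orientation. Representations are complex unless stated otherwise, and $\one$ is the trivial representation. We write $\varphi=(1+\sqrt5)/2$.
\end{convention}

\section{Preliminaries}

\subsection{Twisted spectra}

For $\lambda\in\R$, let $\EE_\lambda$ be the space of smooth functions on $\HH$ that are eigenfunctions of the Laplacian with eigenvalue $\lambda$. The isometry group of $\HH$ acts on $\EE_\lambda$.

\begin{definition}
Let $\Gamma$ be a cocompact Fuchsian group, and $\rho$ a representation of $\Gamma$ of finite dimension and with finite image. We set
\[ m_\lambda(\Gamma,\rho):=\dim\Hom_\Gamma(\rho,\EE_\lambda)\ .\]
If $h$ is an isometry of $\HH$ normalizing $\Gamma$, we write $\rho^h$ for the representation $\gamma\mapsto\rho(h\gamma h^{-1})$.
\end{definition}

The number $m_\lambda(\Gamma,\rho)$ only depends on the isomorphism class of $\rho$, and it is additive in $\rho$. If $\Gamma$ is torsion-free, then $m_\lambda(\Gamma,\one)$ is the multiplicity of $\lambda$ in the spectrum of the surface $\Gamma\backslash\HH$.

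\begin{lemma}\label{twist}
With this notation, the following hold.
\begin{enumerate}[(i)]
\item If $\Gamma'\subset\Gamma$ has finite index, then $m_\lambda(\Gamma',\one)=m_\lambda(\Gamma,\Ind_{\Gamma'}^{\Gamma}\one)$.
\item If $h$ normalizes $\Gamma$, then $m_\lambda(\Gamma,\rho^h)=m_\lambda(\Gamma,\rho)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is Frobenius reciprocity. For (ii), the map $f\mapsto h^{-1}\circ f$ is an isomorphism from $\Hom_\Gamma(\rho,\EE_\lambda)$ onto $\Hom_\Gamma(\rho^h,\EE_\lambda)$.
\end{proof}

\subsection{Two covers of the doubled pentagon}

\begin{notation}
Let $P\subset\HH$ be a regular pentagon with right angles, and let $v_1,\ldots,v_5$ be its vertices in cyclic order (indices are taken modulo 5). Let $c_i$ be the half-turn about $v_i$. It is the product of the reflections in the two sides through $v_i$. The $c_i$ generate the orientation-preserving subgroup of the reflection group of $P$, which has the presentation
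\[ \Gamma=\bigl\langle c_1,\ldots,c_5\ \big\vert\ c_1^2=\cdots=c_5^2=c_1c_2c_3c_4c_5=1\bigr\rangle\ .\]
The quotient $\Gamma\backslash\HH$ is the double of $P$, and has area $\pi$. Every non-trivial element of finite order in $\Gamma$ is conjugate to some $c_i$.

Let $r$ be the rotation of $P$ with $r(v_i)=v_{i+1}$. Then $rc_ir^{-1}=c_{i+1}$, so $r$ normalizes $\Gamma$.
\end{notation}

Let $V=\{1,e_1,e_2,e_3\}$ be the Klein four-group, and let
\[ W:=(V\times V)\rtimes\langle s\rangle\ ,\]
where the involution $s$ exchanges the two factors. We define homomorphisms $\theta_\pm\colon\Gamma\to W$ by the following table.
\begin{equation}\label{theta}
\begin{array}{c|ccccc}
 & c_1 & c_2 & c_3 & c_4 & c_5\\ \hline
\theta_+ & (e_2,e_3) & (e_1,e_3) & (e_1,e_2) & (e_2,e_2)s & s\\
\theta_- & (e_2,e_3) & (e_3,e_1) & (e_1,e_2) & s & s
\end{array}
\end{equation}
All entries have order 2. The product of the first three entries is $(e_2,e_2)$ in the first row and $(1,1)$ in the second. Hence each row has product 1, and $\theta_\pm$ is well defined.

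Let $\eta\colon\Gamma\to\{\pm1\}$ be the character with $\eta(c_i)=1$ for $i\le 3$ and $\eta(c_4)=\eta(c_5)=-1$. Its kernel $\Gamma_0$ is the preimage of $V\times V$, under $\theta_+$ as well as under $\theta_-$.

\begin{definition}
Let $\psi_\pm:=\pr_1\circ\,\theta_\pm\colon\Gamma_0\to V$. We set
\[ \Gamma_\pm:=\ker\psi_\pm=\theta_\pm^{-1}(1\times V)\ ,\qquad X_\pm:=\Gamma_\pm\backslash\HH\ .\]
\end{definition}

\begin{lemma}\label{genus}
The maps $\psi_\pm$ are surjective, the groups $\Gamma_\pm$ are torsion-free, and $X_\pm$ are compact hyperbolic Riemann surfaces of genus 3.
\end{lemma}

\begin{proof}
We have $\psi_\pm(c_1)=e_2$ and $\psi_\pm(c_3)=e_1$. So $\psi_\pm$ is surjective, and $\Gamma_\pm$ has index 8 in $\Gamma$. The conjugates of $1\times V$ in $W$ are $1\times V$ and $V\times 1$, and neither contains an entry of \eqref{theta}. Thus $\Gamma_\pm$ contains no conjugate of any $c_i$, i.e.\ it is torsion-free. The surface $X_\pm$ has area $8\pi$, so its genus is 3.
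\end{proof}

\subsection{Splitting into characters}

For $j=1,2,3$, let $\chi_j$ be the character of $V$ with kernel $\{1,e_j\}$. Put
\[ I=\begin{pmatrix}1&0\\0&1\end{pmatrix}\ ,\qquad A=\begin{pmatrix}1&0\\0&-1\end{pmatrix}\ ,\qquad B=\begin{pmatrix}0&1\\1&0\end{pmatrix}\ .\]

\begin{proposition}\label{splitting}
There are isomorphisms of representations of $\Gamma$
\[ \Ind_{\Gamma_\pm}^\Gamma\one\ \cong\ \one\oplus\eta\oplus\rho_1^\pm\oplus\rho_2\oplus\rho_3^\pm\ ,\]
where the two-dimensional summands are given by
\begin{equation}\label{rho}
\begin{array}{c|rrrrr}
 & c_1 & c_2 & c_3 & c_4 & c_5\\ \hline
\rho_1^+ & -I & A & A & -B & B\\
\rho_1^- & -I & -A & A & B & B\\
\rho_2 & A & -I & -A & B & B\\
\rho_3^+ & -A & -A & -I & -B & B\\
\rho_3^- & -A & A & -I & B & B
\end{array}
\end{equation}
\end{proposition}

\begin{proof}
Since $\psi_\pm$ identifies $\Gamma_0/\Gamma_\pm$ with $V$, we have
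\[ \Ind_{\Gamma_\pm}^{\Gamma_0}\one\ \cong\ \one\oplus\bigoplus_{j=1}^3\chi_j\circ\psi_\pm\ .\]
We now induce from $\Gamma_0$ to $\Gamma$, using the coset representatives $1$ and $c_5$. The trivial character gives $\one\oplus\eta$. As $\theta_\pm(c_5)=s$, the character $\chi_j\circ\psi_\pm$ gives $R_j\circ\theta_\pm$, where $R_j$ is the representation of $W$ defined by
\[ R_j(v,v')=\begin{pmatrix}\chi_j(v)&0\\0&\chi_j(v')\end{pmatrix}\ ,\qquad R_j(s)=B\ .\]
Applying $R_j$ to the entries of \eqref{theta} yields \eqref{rho}. For $j=2$, the two rows of \eqref{theta} give the same result.
\end{proof}

\subsection{Equations}

\begin{proposition}\label{equations}
The curves $C_\pm$ defined by \eqref{quartic} are smooth, and $X_\pm$ is biholomorphic to $C_\pm$.
\end{proposition}

\begin{proof}
We describe both curves as $V$-covers of $\PP^1$, and compare the branching.

\medskip
\textbf{Step 1: the quotient by $\Gamma$.} Map $P$ conformally onto the unit disc, sending the centre to $0$. This map conjugates $r$ to a rotation of the disc, so the images $\zeta_i$ of the $v_i$ are the vertices of a regular Euclidean pentagon. By Schwarz reflection, the map extends to an isomorphism $\Gamma\backslash\HH\cong\PP^1$.

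Let $u$ be its composition with the M\"obius transformation sending $\zeta_5,\zeta_2,\zeta_4$ to $0,1,\infty$. Then $u$ is real and positive on the sides $v_1v_2$ and $v_2v_3$. As $\zeta_2$ is equidistant from $\zeta_4$ and $\zeta_5$, we have $|u(v_i)|=|\zeta_i-\zeta_5|/|\zeta_i-\zeta_4|$. The ratio of diagonal to side in a regular pentagon is $\varphi$, and so
\[ u(v_1)=\varphi^{-1}\ ,\qquad u(v_2)=1\ ,\qquad u(v_3)=\varphi\ .\]

\medskip
\textbf{Step 2: the branching of $X_\pm$.} The double cover $\Gamma_0\backslash\HH\to\Gamma\backslash\HH$ is branched exactly over $u=0$ and $u=\infty$. Hence $\Gamma_0\backslash\HH\cong\PP^1$ has a coordinate $w$ with $w^2=u$ and $w\circ c_5=-w$. Along the sides $v_1v_2$ and $v_2v_3$ the function $w$ is real and non-zero, and we may take it to be positive. Writing $a:=\sqrt\varphi$, we get
\[ w(v_1)=a^{-1}\ ,\qquad w(v_2)=1\ ,\qquad w(v_3)=a\ .\]

The $V$-cover $X_\pm\to\Gamma_0\backslash\HH$ is branched at the six points $w(v_i)$ and $-w(v_i)$, for $i=1,2,3$. The local monodromy at $w(v_i)$ is $\psi_\pm(c_i)$, which is the first component of $\theta_\pm(c_i)$. The local monodromy at $-w(v_i)$ is $\psi_\pm(c_5c_ic_5)$, which is the second component. From \eqref{theta} we read off that the monodromy of $X_\pm$ is
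\[ e_1\ \hbox{at}\ w=a,\ \pm1\ ;\qquad e_2\ \hbox{at}\ w=a^{-1},\ -a\ ;\qquad e_3\ \hbox{at}\ w=-a^{-1},\ \mp1\ .\]
Put $t:=\pm a$, and in the case of $X_-$ replace $w$ by $-w$. In both cases the monodromy becomes
\begin{equation}\label{branch}
e_1\ \hbox{at}\ w=t,\ 1\ ;\qquad e_2\ \hbox{at}\ w=t^{-1},\ -t\ ;\qquad e_3\ \hbox{at}\ w=-t^{-1},\ -1\ .
\end{equation}
Note that $t+t^{-1}=\pm\sqrt{\varphi+2+\varphi^{-1}}=\pm\sqrt{2+\sqrt5}=\sigma$.

\medskip
\textbf{Step 3: the branching of $C_\pm$.} Let $Q$ be the quadratic form such that $F_\sigma=Q(x^2,y^2,z^2)$. Consider the polynomials
\[ q_x=-\frac{(w-t)(w-1)}{t-1}\ ,\qquad q_y=\frac{(w+1)(tw+1)}{t-1}\ ,\qquad q_z=\frac{(w+t)(tw-1)}{(t-1)^2}\ .\]
Their six roots are the six distinct points of \eqref{branch}. The map $q=(q_x:q_y:q_z)\colon\PP^1\to\PP^2$ takes the values
\[
\begin{array}{c|ccccc}
w & 1 & t & -1 & -t^{-1} & -t\\ \hline
q(w) & (0:2:1) & (0:\sigma:2) & (2:0:1) & (\sigma:0:2) & (-2:\sigma-2:0)
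\end{array}
\]
The first three of these points are not collinear, because $\sigma\ne4$. So $q$ is an isomorphism onto a smooth conic $D$.

The form $Q$ vanishes at the first four points, since
\[ Q(0,Y,Z)=Q(Y,0,Z)=(Y-2Z)\bigl(Y-\tfrac{\sigma}{2}Z\bigr)\ .\]
It vanishes at the fifth point as well, since
\[ Q(-2,\sigma-2,0)=4+(\sigma-2)^2-\bigl((\sigma-2)^2+4\bigr)=0\ .\]
Thus $Q(q_x,q_y,q_z)$ is a polynomial in $w$ of degree at most 4 with five roots. It is therefore zero, and $D=\{Q=0\}$.

The conic $D$ meets each coordinate line in two distinct points, and it passes through no coordinate point. Hence its preimage $C_\pm$ under the map $(x:y:z)\mapsto(x^2:y^2:z^2)$ is smooth. The morphism $C_\pm\to D\cong\PP^1$ is Galois, with group formed by the sign changes of the coordinates. Let us identify the sign changes of $x$, $z$, $y$ with $e_1$, $e_2$, $e_3$ respectively. Then the local monodromies of $C_\pm$ are given by \eqref{branch}.

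An abelian cover of $\PP^1$ is determined by its local monodromies, so $X_\pm\cong C_\pm$.
\end{proof}

\subsection{Two invariants of plane quartics}
\label{ss:inv}

We recall two classical invariants (cf.\ \cite{Sal}, \cite{Dix}). Write a ternary quartic form as $F=\sum a_{ijkl}\,x_ix_jx_kx_l$, with $a_{ijkl}$ symmetric in its indices. The cubic invariant is
\[ I_3(F):=\frac16\sum_{\alpha,\beta,\gamma,\delta\in S_3}\sgn(\alpha\beta\gamma\delta)\prod_{m=1}^3a_{\alpha(m)\beta(m)\gamma(m)\delta(m)}\ .\]
The catalecticant $I_6(F)$ is the determinant of the $6\times6$ matrix $(a_{ijkl})$, with rows indexed by the pairs $i\le j$ and columns by the pairs $k\le l$. For $M\in\GL_3(\C)$ one has
\begin{equation}\label{weight}
I_3(F\circ M)=(\det M)^4\,I_3(F)\ ,\qquad I_6(F\circ M)=(\det M)^8\,I_6(F)\ .
\end{equation}
For a quartic of the shape
\[ F=a_1x^4+a_2y^4+a_3z^4+6b_1y^2z^2+6b_2x^2z^2+6b_3x^2y^2\ ,\]
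these definitions give
\begin{equation}\label{inv}
\begin{split}
I_3(F)&=a_1a_2a_3+3(a_1b_1^2+a_2b_2^2+a_3b_3^2)+6b_1b_2b_3\ ,\\
I_6(F)&=b_1b_2b_3\,\det\begin{pmatrix}a_1&b_3&b_2\\ b_3&a_2&b_1\\ b_2&b_1&a_3\end{pmatrix}\ .
\end{split}
\end{equation}

\section{The main result}

\begin{theorem}\label{main}
The hyperbolic surfaces $C_+$ and $C_-$ are isospectral.
\end{theorem}

\begin{proof}
By Proposition \ref{equations}, we may work with $X_+$ and $X_-$. We claim that, for the rotation $h:=r^2$, there are isomorphisms
\begin{equation}\label{swap}
(\rho_3^-)^h\cong\rho_1^+\ ,\qquad (\rho_3^+)^h\cong\rho_1^-\ .
\end{equation}
Since $hc_ih^{-1}=c_{i+2}$, the values of these two twists on $(c_1,\ldots,c_5)$ are obtained by cyclically shifting the last two rows of \eqref{rho}:
\[ (\rho_3^-)^h\colon\ (-I,\ B,\ B,\ -A,\ A)\ ,\qquad (\rho_3^+)^h\colon\ (-I,\ -B,\ B,\ -A,\ -A)\ .\]
The matrices $A$ and $B$ are anticommuting involutions. Hence conjugation by $T:=(A+B)/\sqrt2$ exchanges $A$ and $B$, while conjugation by $A$ fixes $A$ and changes the sign of $B$.

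Conjugating the first tuple by $T$ gives $(-I,A,A,-B,B)$, which is $\rho_1^+$. Conjugating the second tuple by $T$ gives $(-I,-A,A,-B,-B)$. A further conjugation by $A$ turns this into $(-I,-A,A,B,B)$, which is $\rho_1^-$. This proves \eqref{swap}.

Now fix $\lambda\in\R$, and abbreviate $m(\rho):=m_\lambda(\Gamma,\rho)$. By Lemma \ref{twist}(i) and Proposition \ref{splitting}, the multiplicity of $\lambda$ in the spectrum of $X_\pm$ is
\[ m(\one)+m(\eta)+m(\rho_1^\pm)+m(\rho_2)+m(\rho_3^\pm)\ .\]
By Lemma \ref{twist}(ii) and \eqref{swap}, we have $m(\rho_1^+)=m(\rho_3^-)$ and $m(\rho_3^+)=m(\rho_1^-)$. So the two multiplicities are equal.
\end{proof}

\begin{theorem}\label{main1}
The hyperbolic surfaces $C_+$ and $C_-$ are not isometric.
\end{theorem}

\begin{proof}
Let us write $F_\pm$ for the form \eqref{quartic} defining $C_\pm$. We first determine the signs of its invariants. In the notation of subsection \ref{ss:inv}, we have $a_1=a_2=1$ and $a_3=\sigma$, while
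\[ b_1=b_2=b:=-\frac{\sigma+4}{12}\ ,\qquad b_3=d:=\frac{(\sigma-2)^2+4}{12(\sigma-2)}\ .\]
The formulas \eqref{inv} become
\[ I_3=\sigma+6b^2+3\sigma d^2+6b^2d\ ,\qquad I_6=b^2\,d\,(1-d)\bigl(\sigma(1+d)-2b^2\bigr)\ .\]
Since $4<2+\sqrt5<4.41$, we have $2<|\sigma|<2.1$. In particular $0<b^2<1$.

Suppose $\sigma>0$. Then $0<\sigma-2<0.1$, so $d>3$. It follows that $1-d<0$ and $\sigma(1+d)-2b^2>0$. Therefore
\begin{equation}\label{plus}
I_3(F_+)>0\ ,\qquad I_6(F_+)<0\ .
\end{equation}

Suppose $\sigma<0$. Then $-4.1<\sigma-2<-4$, so $-1<d<0$. It follows that $1-d>0$ and $\sigma(1+d)-2b^2<0$. Therefore
\begin{equation}\label{minus}
I_6(F_-)>0\ .
\end{equation}

Now assume that $C_+$ and $C_-$ are isometric. An isometry is either holomorphic or antiholomorphic. As $F_+$ has real coefficients, complex conjugation is an antiholomorphic automorphism of $C_+$. So in either case $C_+$ and $C_-$ are biholomorphic. A smooth plane quartic is canonically embedded, and so the isomorphism comes from a projective transformation. After rescaling, there is thus $M\in\GL_3(\C)$ with $F_-=F_+\circ M$.

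Put $\mu:=(\det M)^4\ne0$. By \eqref{weight} and \eqref{plus}, the number $\mu=I_3(F_-)/I_3(F_+)$ is real. Hence
\[ I_6(F_-)=\mu^2\,I_6(F_+)<0\ ,\]
which contradicts \eqref{minus}.
\end{proof}

\begin{corollary}
For every $g\ge3$, there exist two compact hyperbolic Riemann surfaces of genus $g$ that are isospectral and not isometric.
\end{corollary}

\begin{proof}
For $g=3$, combine Theorems \ref{main} and \ref{main1}. Such pairs are constructed in \cite{Bu1} for $g=5$ and $g\ge7$, and in \cite{BT} for $g=4$ and $g=6$.
\end{proof}

\section{Closing remarks}

\begin{remark}\label{sunada}
Our pair fits into Sunada's framework. The group $\Lambda:=\langle\Gamma,r\rangle$ contains $\Gamma$ as a normal subgroup of index 5, and is the triangle group of signature $(2,5,5)$. A representation of $\Gamma$ and its twist by $r$ induce isomorphic representations of $\Lambda$. So Proposition \ref{splitting} and \eqref{swap} give
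\[ \Ind_{\Gamma_+}^\Lambda\one\ \cong\ \Ind_{\Gamma_-}^\Lambda\one\ .\]
Let $N\subset\Gamma_+\cap\Gamma_-$ be a normal subgroup of finite index in $\Lambda$. Then $H_\pm:=\Gamma_\pm/N$ are almost conjugate subgroups of index 40 in the finite group $G:=\Lambda/N$. Since $\Lambda$ is arithmetic \cite{Tak}, so are the surfaces $C_\pm$.
\end{remark}

\begin{remark}
The Jacobians of $C_+$ and $C_-$ are isogenous, as is always the case for such pairs (cf.\ \cite{PR}). Indeed, the group $G$ of Remark \ref{sunada} acts holomorphically on $Y:=N\backslash\HH$. The $\QQ[G]$-modules $\QQ[G/H_\pm]$ are isomorphic, and there are isomorphisms of Hodge structures
\[ H^1(C_\pm,\QQ)\ \cong\ \Hom_G\bigl(\QQ[G/H_\pm],H^1(Y,\QQ)\bigr)\ .\]
The two curves are also Galois conjugate, because $\pm\sqrt{2+\sqrt5}$ are roots of the irreducible polynomial $\sigma^4-4\sigma^2-1\in\QQ[\sigma]$.
\end{remark}

\begin{remark}
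The proof of Theorem \ref{main} uses the rotation of order 5, which forces the pentagon to be regular. We therefore obtain a single pair, and we do not know whether there are infinitely many isospectral non-isometric pairs in genus 3.
\end{remark}

\begin{remark}
The construction says nothing about genus 2. This is now the only genus for which it is unknown whether a compact Riemann surface is always determined, up to isometry, by its spectrum.
\end{remark}

\end{document}
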